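# Generic fission of the KdV line soliton under the KP-I flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rousset and Tzvetkov proved that, above a critical transverse period, some small perturbations of the KdV soliton leave a neighbourhood of its orbit under the KP-I flow. We describe the evolution of every $L^2$-small finite-energy perturbation for all positive times. The data that stay near the orbit form a real-analytic manifold $W$ of explicit finite codimension. Every other solution leaves at a time comparable to $|\log \operatorname{dist}(u_0,W)|$. For all large times it is close to a smaller line soliton plus one or more separating Zaitsev waves.

## 1. Introduction

Consider the KP-I equation
$$u_t+6uu_x+u_{xxx}-3\partial_x^{-1}u_{yy}=0,\qquad (x,y)\in\mathbb R\times\mathbb T,\quad \mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1}$$
and its line soliton $Q(x-4\kappa^2t)$, where $Q=2\kappa^2\operatorname{sech}^2\kappa x$. By scaling, this is the problem of [RT1] with period $2\pi L$, where $\kappa^2=\sqrt3L/4$. Their hypothesis $L>4/\sqrt3$ becomes $\kappa>1$.

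We use the measure $dx\,dy/2\pi$ and write $\langle\cdot\rangle$ for the mean in $y$. Unmarked norms and distances are those of $L^2$. Put $d(u)=\inf_{x_0}\|u-Q(\cdot-x_0)\|$.

Let $E=\{u\text{ real}:u,u_x,\partial_x^{-1}u_y\in L^2\}$. Let $E^\infty$ be the dense subspace of functions whose $x$-derivatives all lie in $E$. Robert [R] proved that (1) has a continuous global flow on $E$ which preserves $E^\infty$ and the $L^2$ norm. "Solution" refers to this flow.

### Previous results

- For $\kappa>1$, the main theorem of [RT1] gives particular data $\delta$-close to $Q$ for which $d(u(t))$ reaches a fixed size at a time $t\sim|\log\delta|$. The unstable modes were found in [APS]. Zakharov [Z] had shown instability by explicit solutions.
- Rousset and Tzvetkov [RT2] proved orbital stability in the energy norm for $\kappa<1$; see also [R]. For $\kappa>1$ they constructed a nontrivial solution converging to the soliton.
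- Yamazaki [Y1] proved stability in the energy norm for $\kappa=1$ and for the nearby Zaitsev waves. Liu and Wei [LW] studied the nondegeneracy and Morse index of the Zaitsev family.
- Exact solutions in which the soliton splits are known [TM, PS, LGZZ].

Centre-stable manifolds of line solitons are known for the Zakharov–Kuznetsov equation [Y2]. For KP-I, I know of no earlier characterization of the unstable data, and no description of general solutions after they leave the soliton.

### New results

Let $N=\lceil\kappa^2\rceil-1$. Put $\kappa_n=\sqrt{\kappa^2-n}$ for integers $n\le N$, and $\kappa_{N+1}=0$. Define the finite-dimensional family
$$\mathcal M=\Big\{2\partial_x^2\log\Big(1+\int_{-\infty}^x\Big|\sum_{n=0}^Nb_ne^{\kappa_nx'-iny}\Big|^2dx'\Big):b_n\in\mathbb C,\ b_0\ne0\Big\}.$$
For $0\le k<m\le N+1$, the function
$$Z_{k,m}=2\partial_x^2\log\Big(\cosh(\kappa_k-\kappa_m)x+\frac{2\sqrt{\kappa_k\kappa_m}}{\kappa_k+\kappa_m}\cos(m-k)y\Big)$$
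is a travelling wave of speed $c_{k,m}=4(\kappa_k^2+\kappa_k\kappa_m+\kappa_m^2)$. It is a Zaitsev wave (a periodic chain of lumps) if $m\le N$. It is the line soliton with parameter $\kappa_k$ if $m=N+1$.

A *partition* is a sequence $0=n_0<\dots<n_r=N+1$. Given one, we write $Z_s=Z_{n_{s-1},n_s}$ and $c_s=c_{n_{s-1},n_s}$. Then $c_1>\dots>c_r$.

**Theorem A.** Let $\kappa>0$. For every $\varepsilon>0$ there is $\delta>0$ such that $u_0\in E$ and $\|u_0-Q\|<\delta$ imply $\operatorname{dist}(u(t),\mathcal M)<\varepsilon$ for all $t\ge0$.

**Theorem B.** Let $\kappa>1$ and $\eta=(16\kappa_N^3/3)^{1/2}$. There are $\varepsilon_0,C>0$ and a real-analytic submanifold $W\ni Q$ of an $L^2$ ball about $Q$, of codimension $2N$, with
$$T_QW=\Big\{v:\int v\,\partial_x(e^{-\kappa_nx}\operatorname{sech}\kappa x)\,e^{iny}=0,\ 1\le n\le N\Big\},$$
which have the following property. For each $\varepsilon\in(0,\varepsilon_0]$ there is $\delta>0$ such that, for $u_0\in E$ with $\|u_0-Q\|<\delta$:

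1. If $u_0\in W$, then $d(u(t))<\varepsilon$ for all $t\ge0$.
2. If $u_0\notin W$, the first time $T_\varepsilon>0$ at which $d(u(t))=\varepsilon$ satisfies
$$C^{-1}|\log\operatorname{dist}(u_0,W)|\le T_\varepsilon\le C|\log\operatorname{dist}(u_0,W)|.$$
3. If $u_0\notin W$, there are a partition with $r\ge2$, a time $T$ and functions $x_s(t),y_s(t)$ such that, for all $t\ge T$,
$$\Big\|u(t)-\sum_{s=1}^rZ_s(x-x_s(t),y-y_s(t))\Big\|\le\varepsilon,\qquad d(u(t))\ge\eta .$$
Moreover $\limsup_{t\to\infty}|x_s(t)/t-c_s|\le\varepsilon$.

Taking $u_0=Q+\delta v$ with any smooth $v\in E\setminus T_QW$ recovers the instability theorem of [RT1]. Smallness is required only in $L^2$, and no constant depends on the energy. The degenerate cases $\kappa^2\in\mathbb N$ are included.

**Corollary C.** For $\kappa\le1$, $Q$ is orbitally stable in the $L^2$ norm. For every $\kappa>1$, so is $Z_{0,1}$, modulo translations in $x$ and $y$. In both statements the data lie in $E$.

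### Method

In exponentially weighted spaces, the embedded eigenvalue of the Lax operator of $Q$ gives rise to $N+1$ conserved eigenvalues. We prove a sharp lower bound for the mass of a potential with such eigenvalues, and determine the cases of equality. Those outside $\mathcal M$ are then excluded by their behaviour as $t\to-\infty$.

The binary Darboux transformation is classical [MS]. Related transformations give $L^2$ stability for KdV and KP-II [MV, MT]. Combining spectral constraints with concentration compactness follows the KdV work [KV]. The function spaces are modelled on [KPV], and the large-weight argument is in the spirit of [T]. Unlike [RT1], the proof uses integrability and does not apply to NLS.

## 2. The Darboux transformation and explicit solutions

Equation (1) is $\partial_tL_u=[P,L_u]$, where
$$L_u=i\partial_y+\partial_x^2+u,\qquad P=-4\partial_x^3-6u\partial_x-3u_x+3i\,\partial_x^{-1}u_y .$$

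**Lemma 1.** Let $u$ be real, $L_u\varphi=z\varphi$ and $\tau>0$, all smooth, with
$$\tau_x=-|\varphi|^2,\qquad\tau_y=2\operatorname{Im}(\bar\varphi\varphi_x)+2(\operatorname{Im}z)\tau .$$
Put $q=\varphi/\sqrt\tau$, $p=|q|^2$ and $\tilde u=u+2\partial_x^2\log\tau=u-2p_x$. Then
$$\langle u^2-\tilde u^2\rangle=F'(x),\qquad F=\big\langle2p_{xx}-8|q_x|^2+4(u-p_x)p+\tfrac23p^3\big\rangle.\tag{2}$$
If $z$ is real, then $\psi=\varphi/\tau$ solves $L_{\tilde u}\psi=z\psi$.

*Proof.* Put $V=u-p_x$, so that $u^2-\tilde u^2=4Vp_x$. Substitution gives
$$iq_y+q_{xx}+(V+p^2/4)q=(\operatorname{Re}z)q.$$
Multiply by $2\bar q_x$ and by $\bar q$, take real parts, and average in $y$:
$$\langle Vp_x\rangle=\partial_x\big\langle(\operatorname{Re}z)p-\operatorname{Re}(iq_y\bar q)-|q_x|^2-p^3/12\big\rangle,$$
$$\big\langle(\operatorname{Re}z)p-\operatorname{Re}(iq_y\bar q)\big\rangle=\big\langle p_{xx}/2-|q_x|^2+Vp+p^3/4\big\rangle.$$
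These give (2). The last assertion follows from the product rule and $i\tau_y+\tau_{xx}=-2\varphi\bar\varphi_x$. ∎

For $0\le n\le N+1$ put $e_n=\exp(\kappa_nx-iny-4\kappa_n^3t)$. Let $A$ be the positive definite matrix $\big((\kappa_n+\kappa_m)^{-1}\big)_{0\le n,m\le N}\oplus(1)$. For a matrix $B$ with independent rows $b^1,\dots,b^r\in\mathbb C^{N+2}$, set
$$H_{ss'}=\sum_{n,m}b^s_ne_nA_{nm}\overline{b^{s'}_me_m},\qquad U_B=2\partial_x^2\log\det H.$$
Thus $H$ is a constant matrix plus $\int_{-\infty}^x\chi^s\overline{\chi^{s'}}$, where $\chi^s=\sum_{n\le N}b^s_ne_n$. By the classical Grammian formula [MS, LGZZ], $U_B$ solves (1).

The *ends* of a row are the smallest and largest indices in its support. We call $B$ *admissible* if the ends of its rows satisfy
$$k_1<m_1\le k_2<m_2\le\cdots .$$
Its *blocks* are the integer intervals $[k_s,m_s)$.

By Cauchy–Binet, $\det H$ is the positive definite form $\Lambda^rA$ evaluated at the vector
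$$v_I=\prod_sb^s_{n_s}e_{n_s},\qquad I=\{n_1<\dots<n_r\}.\tag{3}$$
A single coordinate dominates as $x\to\pm\infty$. Hence $U_B$, $\partial_x^{-1}\partial_yU_B$ and their derivatives decay exponentially. Also, the translate $U_B(t,x_0+\cdot,\cdot)$ depends continuously, for locally uniform convergence, on the projective class of $v(t,x_0,0)$.

Put $\mu_j=\frac{16}3(\kappa_j^3-\kappa_{j+1}^3)$ for $j\le N$, and $\mu(J)=\sum_{j\in J}\mu_j$. Note that $\mu_j\ge\mu_N=\eta^2$. For a single row $b$ with ends $k,m$,
$$\int U_b=4(\kappa_k-\kappa_m),\qquad\|U_b\|^2=\tfrac{16}3(\kappa_k^3-\kappa_m^3).\tag{4}$$
The first formula is immediate. The second is (2) with $u=0$, $\varphi=\chi(-x,y)$ and $\tau=H(-x,y)$. Lemma 1 also shows that $(L_{U_b}-\kappa^2)(\chi/H)=0$.

If $b$ has support $\{k,m\}$, then $U_b$ is a translate of $Z_{k,m}$. The set $\mathcal M$ consists of the $U_b$ with ends $0,N+1$. We call $U_B$ *extremal* if $B$ is admissible and $\|U_B\|^2=\sum_s\mu([k_s,m_s))$.

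An *ordered train* is a sequence $\sum_sU_{b^s}(0,x-x^s_\nu,y)$ in which the fixed rows $b^s$ have ends $n_{s-1},n_s$ forming a partition, and $x_\nu^s-x_\nu^{s+1}\to+\infty$.

**Lemma 2.** All the limits below are in $L^2$.

(a) If $U_B$ is extremal, there are $x_s,y_s$ such that $U_B(t)-\sum_sZ_{k_s,m_s}(x-c_{k_s,m_s}t-x_s,y-y_s)\to0$ as $t\to-\infty$.

(b) If $b$ is a single row, the same holds for $U_b$ as $t\to+\infty$, with $(k_s,m_s)$ running over the consecutive pairs in the support of $b$.

(c) The distance from an ordered train to $\mathcal M$ tends to zero.

(d) There is $\varepsilon_1>0$ with the following property. Let $V_\nu=\sum_sZ_s(x-x_\nu^s,y-y_\nu^s)$ for a partition, with $|x_\nu^s-x_\nu^{s'}|\to\infty$ for $s\ne s'$. If $\limsup\operatorname{dist}(V_\nu,\mathcal M)\le\varepsilon_1$, then $x_\nu^1>\dots>x_\nu^r$ for large $\nu$.

(e) Every separating sum $V_\nu$ as in (d) with $r\ge2$ satisfies $\liminf d(V_\nu)>\eta$.

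*Proof.* In (a)–(c), the masses of the summands add up to the total mass by (4). It therefore suffices to prove local convergence near each centre.

(a) On the line $x=ct$ with $c=c_{k_s,m_s}$ and $t<0$, we have $\log|e_n|=|t|(4\kappa_n^3-c\kappa_n)$. This is strictly convex in $\kappa_n$, and takes equal values at $n=k_s$ and $n=m_s$. So exactly two coordinates $v_I,v_{I'}$ dominate in (3). They use $k_{s'}$ for $s'<s$, $m_{s'}$ for $s'>s$, and either end of row $s$. Cauchy's determinant formula gives, for the corresponding minors,
$$\frac{A_{II'}^2}{A_{II}A_{I'I'}}=\frac{4\kappa_{k_s}\kappa_{m_s}}{(\kappa_{k_s}+\kappa_{m_s})^2}.$$
Hence the limit is a translate of $Z_{k_s,m_s}$.

(b) For $t>0$ the exponent is strictly concave, so the chosen consecutive pair dominates.

(c) Translation replaces $b_n^s$ by $b_n^se^{-\kappa_nx_\nu^s}$. Multiply these rows by scalars so that they agree at their common ends, and concatenate them. The resulting row defines an element of $\mathcal M$. At $x=x_\nu^s$, its entries $b_ne_n$ outside row $s$ are negligible, by the ordering of the centres.

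(d) Otherwise a diagonal argument gives such a sequence $V_\nu$, indices $s<s'$ with $x_\nu^{s'}-x_\nu^s\to+\infty$, and $U_{b^\nu}\in\mathcal M$ with $\|V_\nu-U_{b^\nu}\|\to0$. Take projective limits of $(b_n^\nu e^{\kappa_nx})_n$ at these two centres. By (4), their ends are $(n_{s-1},n_s)$ and $(n_{s'-1},n_{s'})$. The ratio of entry $n_{s'}$ to entry $n_{s-1}$ is therefore bounded at $x_\nu^s$. It decays exponentially in $x$, so it tends to zero at $x_\nu^{s'}$. This is a contradiction.

(e) A translate of $Q$ is asymptotically orthogonal to all but one summand, say $Z_s$. Its squared distance to $V_\nu$ is then at least $(\|Q\|-\|Z_s\|)^2+\mu_N-o(1)$. ∎

We also need a finite-time stability estimate. Let $V$ be a finite sum of translates of admissible $U_B$. It solves (1) with an error $\mathcal E$. On bounded time intervals, $\mathcal E$ tends to zero in $L^2$ as the translates separate. Every solution $u$ satisfies
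$$\|u(t)-V(t)\|\le e^{3|t|\|V_x\|_\infty}\Big(\|u(0)-V(0)\|+\Big|\int_0^t\|\mathcal E\|\Big|\Big).\tag{5}$$
For data in $E^\infty$, this follows from
$$\tfrac12\tfrac d{dt}\|u-V\|^2=-3\int V_x(u-V)^2-\int\mathcal E\,(u-V).$$
It extends to $E$ by continuity of the flow.

## 3. The Lax operator in weighted spaces

Let $\Pi_{\ge K}$ retain the $y$-frequencies $|n|\ge K$. For a unit interval $I$ in $x$, put
$$\|f\|_{Y(I)}=\|f\|_{L^1(I;L^2_y)},\qquad\|\varphi\|_{S(I)}=\|\varphi\|_{L^2(I;C_y)},$$
$$\|\varphi\|_{X(I)}=\|\varphi\|_{W^{1,\infty}(I;L_y^2)}+\sup_{K\ge1}K^{1/8}\|\Pi_{\ge K}\varphi\|_{S(I)}.$$
The embedding $X(I)\subset S(I)$ is compact by Arzelà–Ascoli. Moreover,
$$\|u\varphi\|_{Y(I)}\le\|u\|_{L^2(I\times\mathbb T)}\|\varphi\|_{S(I)}.$$
We also have $X(I)\subset L^8(I\times\mathbb T)$. Indeed, $g=|\varphi|^2$ lies in $L^\infty_yL^1_x\cap L^2_yH^1_x$, and $\|g\|_{L^4(I)}^4\lesssim\|g\|_{L^1(I)}^2\|g\|_{H^1(I)}^2$.

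Let $I_l=[l,l+1]$. For a weight $\omega$, the norm of $X_\omega$ is the $\ell^2(\mathbb Z)$ norm of $\omega(l)\|\varphi\|_{X(I_l)}$. Define $Y_\omega$ and $S_\omega$ in the same way. A numerical subscript $a$ means $\omega=e^{ax}$. Multiplication by $u\in L^2$ is compact from $X_\omega$ to $Y_\omega$.

**Lemma 3.** Let $\lambda\in\mathbb R$, $a>0$ and $a^2\notin\lambda+\mathbb Z$. For $f\in Y_a$, the equation $(L_0-\lambda)\varphi=f$ has a unique solution $G_af$ with $e^{ax}G_af\in L^2$. The map $G_a:Y_a\to X_a$ is bounded, also when $\ell^2$ is replaced by $\ell^\infty$. If $\lambda$ is fixed and $a^2=\lambda+M+\frac12$ with integer $M\to\infty$, then
$$\|e^{ax}G_af\|_{L^2_xC_y}\le o(1)\|e^{ax}f\|_{L^1_xL^2_y}.\tag{6}$$

*Proof.* Put $\zeta_n=\sqrt{\lambda-n}$. On the mode $e^{-iny}$, let $G_a$ be convolution with
$$\Gamma_n=-\frac{e^{-\zeta_n|x|}}{2\zeta_n}\quad\text{if }\lambda-n>a^2,\qquad\Gamma_n=-1_{x<0}\frac{\sinh\zeta_nx}{\zeta_n}\quad\text{otherwise}.$$
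The quotient means $x$ when $\zeta_n=0$. Uniqueness is clear mode by mode.

By Minkowski's and Young's inequalities, boundedness follows once we show, for some $c>0$, that
$$\Big\|\sum_n\Gamma_ng_ne^{-iny}\Big\|_{X([s,s+1])}\lesssim e^{-as-c|s|}\|g\|_{\ell^2},\qquad s\in\mathbb R.$$
We have $|\Gamma_n|+|\Gamma_n'|\lesssim e^{-ax-c|x|}$ uniformly in $n$. This bounds the first part of the norm, and handles any finite set of modes. For $n\le-K$ with $K$ large, Cauchy–Schwarz in $n$ gives the factor $(\sum_{n\le-K}|n|^{-3/2})^{1/2}\lesssim K^{-1/4}$.

For large positive $n$, van der Corput's second derivative test gives
$$\Big|\sum_{K\le n<2K}e^{ix\sqrt{n-\lambda}-iny}\Big|\lesssim K^{3/4}|x|^{-1/2},\qquad0<|x|\le1,$$
uniformly in $y$. Apply $TT^*$ and Schur's test with an arbitrary measurable choice $y=y(x)$. This yields
$$\Big\|\sum_{K\le n<2K}g_ne^{\pm ix\sqrt{n-\lambda}-iny}\Big\|_{S(I)}\lesssim K^{3/8}\|g\|_{\ell^2}.$$
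The factor $|\zeta_n|^{-1}$ and a dyadic sum give the required $K^{-1/8}$.

For (6), the same estimate bounds the contribution of the modes $n>M$ by $O(M^{-1/8})$. For the other modes, direct integration gives
$$\|e^{ax}\Gamma_n\|_{L^2}^2=\frac1{4\,|M+n+\frac12|\,\max(a,\operatorname{Re}\zeta_n)}.$$
The sum over $n\le M$ is $O(a^{-1}\log a)$, and Cauchy–Schwarz completes the proof. ∎

From now on $G_a$ refers to $\lambda=\kappa^2$, unless stated otherwise. For $j\le N$ fix $a_j\in(\kappa_{j+1},\kappa_j)$. Fix also an open disc $D_j$ about $\kappa^2$ on which $1-(z-\kappa^2)G_{a_j}$ is invertible on $X_{a_j}$.

We call $z\in D_j$ a *$j$-eigenvalue* of $u\in L^2$ if $L_u\varphi=z\varphi$ has a nonzero solution in $X_{a_j}$. Equivalently, the index-zero Fredholm operator
$$T_u(z)=1+G_{a_j}(u-z+\kappa^2)$$
is not invertible. Put $E_j(u)=\ker T_u(\kappa^2)$.

**Lemma 4.** Let $u\in L^2$.

(a) $E_j(u)$ does not depend on the choice of $a_j$. It is zero for all sufficiently negative $j$.

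(b) The $j$-eigenvalues of $u$ are discrete in $D_j$. If $u_\nu\to u$ in $L^2$, they are exactly the limits in $D_j$ of $j$-eigenvalues of $u_\nu$. The corresponding normalized eigenfunctions converge in $X_{a_j}$ along a subsequence.

(c) Suppose $w_\nu$ is bounded in $L^2$ and has $j$-eigenvalues tending to $\kappa^2$. Then, along a subsequence, $w_\nu(\cdot+x_\nu)\rightharpoonup U$ for some $x_\nu$, with $E_j(U)\ne0$.

*Proof.* (a) The kernel of $G_a$ is the same for all $a\in(\kappa_{j+1},\kappa_j)$. Given two such weights, split $u=u_1+u_2$ with $u_1$ compactly supported and $u_2$ small. The Neumann series for $\varphi=-(1+Gu_2)^{-1}G(u_1\varphi)$ converges in both spaces. The second assertion follows from (6).

(b) Define $E_j(u,\lambda)$ in the same way for real $\lambda>j$, using weights with $\lambda-j-1<a^2<\lambda-j$. Consider the set of $\lambda$ such that $E_j(u,\lambda')\neq0$ for all real $\lambda'$ near $\lambda$. By the analytic Fredholm theorem, this set is open and closed in $(j,\infty)$.

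Multiplication by $e^{iMy}$ identifies $E_j(u,\kappa^2+M)$ with $E_{j-M}(u)$, which is zero for large $M$. So the set is empty, and the analytic Fredholm theorem gives discreteness.

Limits of eigenvalues are eigenvalues, because invertibility is an open condition. Conversely, suppose that along a subsequence $T_{u_\nu}$ is invertible throughout a small disc about an eigenvalue of $u$. The maximum principle then bounds the inverses uniformly, which is impossible. Convergence of eigenfunctions follows from the compactness of $G_{a_j}u$.

(c) Translate and normalize the eigenfunctions so that
$$\sup_le^{a_jl}\|\varphi_\nu\|_{S(I_l)}=\|\varphi_\nu\|_{S(I_0)}=1.$$
Lemma 3 gives $\|\varphi_\nu\|_{X(I_l)}\lesssim e^{-a_jl}$. Along a subsequence, $\varphi_\nu\to\varphi\neq0$ in every $S(I_l)$, and the translated potentials converge weakly to some $U$. Then $L_U\varphi=\kappa^2\varphi$ and $U\varphi\in Y_{a_j}$. The free solution $\varphi+G_{a_j}(U\varphi)$ has local norms $O(e^{-a_jl})$, so it vanishes. Thus $\varphi\in X_{a_j}$. ∎

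**Lemma 5.** The $j$-eigenvalues are conserved by the flow on $E$. For a solution in $E^\infty$, an eigenfunction can be chosen locally in time so that $\varphi_t=P\varphi$. It then satisfies
$$\partial_t|\varphi|^2+\partial_x\big(4\partial_x^2|\varphi|^2-12|\varphi_x|^2+6u|\varphi|^2\big)=0.\tag{7}$$

*Proof.* By Lemma 4(b) and continuity of the flow, we may assume $u\in C(\mathbb R;E^\infty)$. Conjugate $L=L_u$ and $P$ by $e^{a_jx}$, and work in $L^2$. Let $\mathcal S_k=\bigcap_mH^m_xH^k_y$. Then $u\in C_t\mathcal S_1$, and $P,P^*$ map $\mathcal S_1$ to $\mathcal S_0$.

The resolvent $\mathcal R=(L-z)^{-1}$ is the conjugate of $T_u(z)^{-1}G_{a_j}$, so its poles have finite rank. The symbol of the conjugated $L_0-\kappa^2$ has modulus $\gtrsim1+|\xi|+|n|^{1/2}$. Hence $\mathcal R$ and $\mathcal R^*$ gain one $x$-derivative. By the equation, they map $\mathcal S_0$ to $\mathcal S_1$, continuously in $t$.

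The identity $u_t=[P,L]$ holds as a form on $\mathcal S_1$. The resolvent identity therefore gives $\partial_t\mathcal R=[P,\mathcal R]$ as a form on $\mathcal S_0$.

Let $z_0$ be an eigenvalue at time $t_0$. For $t$ near $t_0$, let $\Pi(t)$ be the Riesz projection for a small circle about $z_0$, and put $\mathcal N=(L-z_0)\Pi$. The projections $\Pi$ and $\Pi^*$ gain a derivative and are idempotent, so they map $L^2$ into $\mathcal S_1$. Thus $P\Pi$ and $\Pi P$ are bounded and norm-continuous in $t$, and
$$\Pi'=[P,\Pi],\qquad\mathcal N'=[P,\mathcal N].$$

Solve $\varphi'=P\Pi\varphi$, starting from an eigenfunction at $t_0$. Then
$$(\varphi-\Pi\varphi)'=\Pi P(\varphi-\Pi\varphi),\qquad(\mathcal N\varphi)'=P\Pi\mathcal N\varphi-\mathcal NP(\varphi-\Pi\varphi).$$
So $\varphi=\Pi\varphi\ne0$ and $\mathcal N\varphi=0$. The set of times at which $z_0$ is an eigenvalue is therefore open. It is closed by Lemma 4(b). Finally, (7) follows by expanding $2\operatorname{Re}(\bar\varphi P\varphi)$. ∎

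**Lemma 6.** Let $0<a<a'$ be different from all the $\kappa_n$. For $l\in\mathbb Z$ put $\omega_l(x)=\min(e^{a(x-l)},e^{a'(x-l)})$. If $\varphi\in X_{\omega_l}$ and $f=(L_0-\kappa^2)\varphi\in Y_{\omega_l}$, there is
$$h\in\operatorname{span}\{e^{-\kappa_nx-iny}:a<\kappa_n<a'\}\quad\text{with}\quad\|\varphi-h\|_{X_{\omega_l}}\le C\|f\|_{Y_{\omega_l}}.$$
The constant $C$ does not depend on $l$.

*Proof.* Take $h=\varphi-G_a(1_{x>l}f)-G_{a'}(1_{x<l}f)$. Lemma 3 gives the bound. Since $h$ is a free solution in $X_{\omega_l}$, it has the stated form. ∎

## 4. A sharp mass inequality

**Proposition 7.** Let $U\in L^2$ be real, and let $\emptyset\ne J\subset\{0,\dots,N\}$. If $E_j(U)\ne0$ for every $j\in J$, then
$$\|U\|^2\ge\mu(J).$$
If equality holds, then $U=U_B(0)$ is extremal, and the blocks of $B$ partition $J$.

*Proof.* Steps 1–3 apply to any real $U\in L^2$ for which some $E_j(U)$ is nonzero.

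Let $j\le N$ be the largest such index, and put $m=j+1$. Choose real $U^\nu\in C_c^\infty$ with $U^\nu\to U$ in $L^2$. By Lemma 4, along a subsequence they have $j$-eigenvalues $z_\nu\to\kappa^2$, with eigenfunctions $\varphi^\nu\to\varphi\in E_j(U)\setminus\{0\}$ in $X_{a_j}$. The $\varphi^\nu$ are smooth, by the symbol bound in the proof of Lemma 5.

Let $k\le j$ be the least index with $\varphi\in E_k(U)$. Put $\tau=\int_x^\infty|\varphi|^2dx'$.

**Step 1: asymptotics.** Apply Lemma 6 with weights $a_k<a_{k-1}$ and $f=-U\varphi$. For each integer $R$,
$$\|U\varphi\|_{Y_{\omega_l}}\le C\|U\|_{L^2(x>R)}\|\varphi\|_{X_{\omega_l}}+C_Re^{-a_{k-1}l}.$$
Since $\varphi\notin E_{k-1}(U)$, we have $e^{a_{k-1}l}\|\varphi\|_{X_{\omega_l}}\to\infty$ as $l\to+\infty$. Hence there are $\gamma_l\ne0$ with
$$\|\varphi-\gamma_le^{-\kappa_k(x-l)-iky}\|_{X_{\omega_l}}=o(|\gamma_l|),\qquad l\to+\infty.\tag{8}$$
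In particular, uniformly for $x\in I_l$ and $y\in\mathbb T$,
$$\tau=|\gamma_l|^2\big(e^{-2\kappa_k(x-l)}/(2\kappa_k)+o(1)\big).$$
So $\tau$ is continuous and positive everywhere. Define $q,p,\psi,\tilde U$ as in Lemma 1, and put $\sigma=1/\tau$. By (8), on $I_l\times\mathbb T$,
$$\|p-2\kappa_k\|_{L^4}+\|p_x\|_{L^2}+\|q_x\|_{L^2}\to0,\qquad l\to+\infty.\tag{9}$$

If $m\le N$, then $\varphi\notin E_m(U)$. The same argument with weights $a_m<a_j$ gives (8) as $l\to-\infty$, with $m$ in place of $k$. If $m=N+1$, then $\varphi\in X_a$ for all small $a>0$, and $\tau$ is bounded below on $x\le0$. In both cases, uniformly in $y$,
$$\sigma=e^{2\kappa_kx+o(x)}\ \ (x\to+\infty),\qquad\sigma=e^{2\kappa_mx+o(|x|)}\ \ (x\to-\infty),\qquad\|q\|_{S(I_l)}\le e^{o(|l|)}.\tag{10}$$

**Step 2: loss of mass.** We claim that
$$\|\tilde U\|^2\le\|U\|^2-\tfrac{16}3(\kappa_k^3-\kappa_m^3).\tag{11}$$
Fix $l$. For large $\nu$, the function $\tau^\nu=\int_x^\infty|\varphi^\nu|^2$ is positive on $x\le l+1$, and Lemma 1 applies there.

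Put $\zeta_n=\sqrt{z_\nu-n}$ with $\operatorname{Re}\zeta_n\ge0$. These real parts decrease strictly in $n$ as long as they are positive. To the left of the support of $U^\nu$, the $n$th mode of $\varphi^\nu$ is a combination of $e^{\pm\zeta_nx}$, or is affine if $\zeta_n=0$. The Cauchy data of the modes decrease rapidly in $n$. Since $\varphi^\nu\in X_{a_j}$, exponential growth as $x\to-\infty$ can occur only for $n\ge m$. In this region,
$$F^\nu\le\langle2p_{xx}-2(p^2)_x+\tfrac23p^3\rangle,\qquad p=p^\nu.$$
There are two cases.

- If some mode grows exponentially, the least such $n$ dominates. Then $p\to2\operatorname{Re}\zeta_n$ and $p_x,p_{xx}\to0$ as $x\to-\infty$.
- Otherwise $\varphi^\nu$ and $\varphi^\nu_x$ are bounded, except possibly for one linearly growing mode, in whose presence $\tau^\nu\asymp|x|^3$. So $p$ and $p_x$ are bounded, and the integral of $p$ over $[-2T,-T]$ is $O(\log T)$. The mean of the upper bound for $F^\nu$ over this interval tends to zero.

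In both cases,
$$\liminf_{x\to-\infty}F^\nu\le\tfrac{16}3(\operatorname{Re}\zeta_m)^3.$$

Let $\theta$ be a smooth nonincreasing function equal to $1$ on $x\le0$ and to $0$ on $x\ge1$. Put $\theta_l=\theta(\cdot-l)$. Integrating (2) gives
$$\int\theta_l(\tilde U^\nu)^2\le\int\theta_l(U^\nu)^2+\int\theta_l'F^\nu\,dx+\tfrac{16}3(\operatorname{Re}\zeta_m)^3.$$
In the middle term, move the derivatives in $p_{xx}$ onto $\theta_l'$.

As $\nu\to\infty$, we have $p^\nu\to p$ locally in $L^4$. Also $p_x^\nu\to p_x$ and $q_x^\nu\to q_x$ locally in $L^2$, and $\operatorname{Re}\zeta_m\to\kappa_m$. So the inequality passes to the limit, by Fatou's lemma on the left. By (9), $\int\theta_l'F\to-\frac{16}3\kappa_k^3$ as $l\to\infty$. This proves (11).

**Step 3: transformation of other solutions.** Call $f$ *regular* if all the local norms
$$|f|_l=\|f\|_{S(I_l)}+\|f\|_{L^8(I_l\times\mathbb T)}+\|f_x\|_{L^2(I_l\times\mathbb T)}$$
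are finite. Both $\varphi$ and $\psi$ are regular. Let $f$ be a regular solution of $L_Uf=\kappa^2f$ such that $|f|_l|\varphi|_l$ decays exponentially as $l\to+\infty$. Put
$$\Omega_f=\int_x^\infty f\bar\varphi\,dx',\qquad Df=f-\Omega_f\psi.$$
The equations give $\partial_y\Omega_f=-i(f_x\bar\varphi-f\bar\varphi_x)$. Hence $(i\partial_y+\partial_x^2)\Omega_f=-2f\bar\varphi_x$. Since $p=\bar\varphi\psi$, the product rule yields
$$L_{\tilde U}\psi=\kappa^2\psi,\qquad L_{\tilde U}Df=\kappa^2Df,$$
and $Df$ is regular.

These product rules are justified by mollification. Indeed, $\Omega_f$ and $\tau=\Omega_\varphi$ are continuous. Their $x$-derivatives are locally in $L^4$. Their $y$-derivatives and second $x$-derivatives are locally in $L^{8/5}$, as are $L_0f$ and $L_0\varphi$.

Direct differentiation also gives
$$\partial_x(\sigma\Omega_f)=-\bar\psi\,Df,\qquad\partial_x(\sigma\Omega_f\bar\Omega_g)=Df\,\overline{Dg}-f\bar g,\tag{12}$$
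$$\partial_y\sigma=-2\operatorname{Im}(\bar\psi\psi_x),\qquad\partial_y(\sigma|\Omega_f|^2)=-2\operatorname{Im}\big(\overline{Df}(Df)_x-\bar ff_x\big).\tag{13}$$

Now let $n<k$ and $0\ne f\in E_n(U)$. By Cauchy–Schwarz, $|\Omega_f\psi|\lesssim|q|e^{-ax}$ for every $a\in(\kappa_{n+1},\kappa_n)$. By (10), $Df\in S_{a_n}$. Lemma 3 then gives $Df\in E_n(\tilde U)$.

If $Df=0$, then (12) gives $f=c(y)\varphi$, and the equation forces $c$ to be constant. This contradicts the minimality of $k$. Thus
$$n<k,\quad E_n(U)\ne0\quad\Longrightarrow\quad E_n(\tilde U)\ne0.\tag{14}$$

**Step 4: iteration.** Put $U_1=U$, and put $U_{s+1}=\tilde U_s$ as long as some $E_j(U_s)$ is nonzero. A subscript $s$ marks the objects constructed at stage $s$. Each stage removes mass at least $\mu_N$, so there are finitely many stages, say $r$.

By (14) and the maximality of $j_s$, the intervals $[k_s,m_s)$ cover $J$. Therefore
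$$\|U\|^2\ge\|U_{r+1}\|^2+\sum_s\mu([k_s,m_s))\ge\mu(J).$$

**Step 5: equality.** In this case $U_{r+1}=0$ and the intervals partition $J$. The index $j_{s+1}\in J$ is not covered by the first $s$ intervals. So $E_{j_{s+1}}(U_s)\ne0$ by (14), and it follows that $m_{s+1}\le k_s$.

Say that a regular solution $f$ has *type* $(k,m)$ if
$$|f|_l\le e^{\kappa_kl+o(l)}\ \ (l\to+\infty),\qquad\sup_y\int_{-\infty}^x|f|^2\le e^{2\kappa_mx+o(|x|)}\ \ (x\to-\infty).$$
By (8), (10) and $\sigma_x=|\psi|^2$, the function $\psi_s$ has type $(k_s,m_s)$.

Consider a stage $s\ge2$. Then $\tau_s\to\infty$ as $x\to-\infty$, so $\sigma_s=\int_{-\infty}^x|\psi_s|^2$. Let $f,g$ be solutions for $U_s$ whose types come from earlier stages. For $x<R$,
$$|\Omega_f(x,y)|\le|\Omega_f(R,y)|+\tau_s(x,y)^{1/2}\|f(\cdot,y)\|_{L^2(-\infty,R)}.$$
Hence $\sigma_s|\Omega_f|^2\to0$ as $x\to-\infty$. Integrating (12) gives
$$\int_{-\infty}^xD_sf\,\bar\psi_s=-\sigma_s\Omega_f,\qquad\int_{-\infty}^xD_sf\,\overline{D_sg}=\int_{-\infty}^xf\bar g+\sigma_s\Omega_f\bar\Omega_g.\tag{15}$$

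If $f$ has type $(k,m)$, then $\kappa_k<\kappa_{k_s}$ and $\kappa_m<\kappa_{m_s}$. Summing Cauchy–Schwarz over unit intervals gives
$$|\Omega_f|\le e^{(\kappa_k-\kappa_{k_s})x+o(x)}\ \ (x\to+\infty),\qquad|\Omega_f|\le e^{(\kappa_m-\kappa_{m_s})x+o(|x|)}\ \ (x\to-\infty).$$
Together with (15), this shows that $D_s$ preserves the type of $f$.

Thus $\chi^s=D_r\cdots D_{s+1}\psi_s$ is a free solution of type $(k_s,m_s)$. Separating Fourier modes, we get
$$\chi^s=\sum_{k_s\le n\le\min(m_s,N)}b_n^se^{\kappa_nx-iny}.$$
Let $H$ be the Gram matrix of the $\chi^s$ on $(-\infty,x)$, with $c(y)=\sigma_1(-\infty,y)\ge0$ added to its first diagonal entry. Here $c=0$ unless $m_1=N+1$. Taking successive Schur complements and using (15) gives
$$\det H=\sigma_1\cdots\sigma_r,\qquad H_{ss}\ge\sigma_s.$$

By (13) and (15), $\partial_yH_{11}=-2\operatorname{Im}(\overline{\chi^1}\chi_x^1)$. The explicit function $\int_{-\infty}^x|\chi^1|^2$ has the same $y$-derivative, so $c$ is constant. Put $b^1_{N+1}=\sqrt c$.

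By (10) and $H_{ss}\ge\sigma_s$, row $s$ has ends exactly $k_s,m_s$. After reversing the order of its rows, $B$ is admissible. Finally,
$$U=2\partial_x^2\log(\sigma_1\cdots\sigma_r)=U_B(0).\qquad∎$$

## 5. Proofs of Theorem A and Corollary C

**Lemma 8.** Let $u_\nu$ be solutions with $u_\nu(0)\to U_*$ in $L^2$. Suppose that $E_j(U_*)\ne0$ for all $j$ in a nonempty set $J\subset\{0,\dots,N\}$, and that $\|U_*\|^2=\mu(J)$. Then for any real times $t_\nu$, along a subsequence,
$$u_\nu(t_\nu)=\sum_\alpha U_{B^\alpha}(0,x-x_\nu^\alpha,y)+o(1)\quad\text{in }L^2.\tag{16}$$
Here the $U_{B^\alpha}$ are extremal, their blocks together partition $J$, and $|x_\nu^\alpha-x_\nu^{\alpha'}|\to\infty$ for $\alpha\ne\alpha'$.

*Proof.* By Lemmas 4(b) and 5, $u_\nu(t_\nu)$ has $j$-eigenvalues tending to $\kappa^2$ for each $j\in J$. Lemma 4(c) gives a sequence of centres for each $j$.

After passing to a subsequence, group $J$ into classes $J_\alpha$ whose centres stay at bounded distance from one another, while different classes separate. The weak limit $U^\alpha$ attached to a class has $E_j(U^\alpha)\ne0$ for all $j\in J_\alpha$. The remainder $w_\nu=u_\nu(t_\nu)-\sum_\alpha U^\alpha(\cdot-x^\alpha_\nu)$ satisfies
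$$\mu(J)=\sum_\alpha\|U^\alpha\|^2+\lim\|w_\nu\|^2.$$
Proposition 7 forces $w_\nu\to0$, with equality for every $U^\alpha$. ∎

The function $\operatorname{sech}\kappa x$ lies in $E_j(Q)$ for $0\le j\le N$, and $\|Q\|^2=\mu(\{0,\dots,N\})$. So Lemma 8 applies to $U_*=Q$.

**Lemma 9.** Let $u_\nu(0)\to Q$ in $L^2$ and $t_\nu\ge0$. Suppose that $\operatorname{dist}(u_\nu(t),\mathcal M)\le\varepsilon_1$ on $[0,t_\nu]$. Then, along a subsequence, $u_\nu(t_\nu)$ is an ordered train plus $o(1)$.

*Proof.* For bounded $t_\nu$ this follows from (5). So assume $t_\nu\to\infty$ and write (16).

Choose $T_\nu\to\infty$ slowly. In particular, take $T_\nu\le t_\nu$, and $T_\nu$ negligible compared with the separations in (16). By (5), Lemma 2(a) and a diagonal argument, $u_\nu(t_\nu-T_\nu)$ is, up to $o(1)$, a separating sum of the waves $Z_s$ of a partition. The waves coming from $B^\alpha$ have centres $x_\nu^\alpha-c_sT_\nu+O(1)$.

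By Lemma 2(d), faster waves must lie to the right of slower ones. Two waves coming from the same $B^\alpha$ lie in the opposite order. Hence each $B^\alpha$ has a single row, and the centres $x_\nu^\alpha$ are correctly ordered. ∎

**Proof of Theorem A.** If the theorem fails, there are $\varepsilon\in(0,\varepsilon_1]$, data $u_\nu(0)\to Q$, and first times $t_\nu$ with $\operatorname{dist}(u_\nu(t_\nu),\mathcal M)=\varepsilon$. This contradicts Lemmas 9 and 2(c). ∎

Consequently, the distance hypothesis of Lemma 9 holds automatically for large $\nu$.

**Proof of Corollary C.** Apply Lemma 8 with $J=\{0\}$ and $U_*=Z_{0,1}$, which equals $Q$ when $\kappa\le1$. The function $\chi/H$ noted after (4) belongs to $E_0(U_*)$. The only extremals with the single block $\{0\}$ are the translates of $Z_{0,1}$. ∎

## 6. The manifold $W$ and the exit time

Let $N\ge1$. We prove Theorem B(1) and B(2) for negative times. The symmetry $(t,x)\mapsto(-t,-x)$ then gives the stated result.

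### Construction of the manifold

The functions
$$g_n=e^{\kappa_nx-iny}(\kappa_n-\kappa\tanh\kappa x),\qquad0\le n\le N,$$
solve $L_Qg_n=\kappa^2g_n$, and $g_0=\kappa\operatorname{sech}\kappa x$. In any Fourier mode, a solution decaying exponentially at $+\infty$ is a multiple of $e^{-\kappa_nx-iny}(\kappa_n+\kappa\tanh\kappa x)$. Its behaviour at $-\infty$ shows that $E_j(Q)=\mathbb Cg_0$ for $0\le j\le N$. By upper semicontinuity of the kernel dimension, $\dim E_N(u)\le1$ for $u$ near $Q$.

Choose $h_0,\dots,h_N\in C_c^\infty(\{|x|<1\})$ with $\int h_n\bar g_m=\delta_{nm}$. Put $\ell(\varphi)=\int\varphi\bar h_0$. Fix $0<a<a'<\kappa_N$. Consider the two operators
$$\mathcal A_0(u,z)(\varphi,\beta_0)=\big((L_u-z)\varphi-\beta_0h_0,\ \ell(\varphi)\big),$$
$$\mathcal A(u,z)(\varphi,\beta_0,\dots,\beta_N)=\Big((L_u-z)\varphi-\sum_{n=0}^N\beta_nh_n,\ \ell(\varphi)\Big).$$
For $\mathcal A_0$ we require $\varphi\in X_{a_0}$ and $L_0\varphi\in Y_{a_0}$, with the graph norm. Its target is $Y_{a_0}\times\mathbb C$. For $\mathcal A$ we use $X_{a_0}\cap X_a$ and $Y_{a_0}\cap Y_a$ instead.

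In the first setting $L_0-\kappa^2$ is invertible. In the second it is injective, and its range $\{f:G_af=G_{a_0}f\}$ has codimension $N$. Thus both operators have index zero at $(Q,\kappa^2)$. Pairing with the $g_n$ (with $g_0$ alone for $\mathcal A_0$) shows that they are injective there. Their inverses therefore exist and are analytic near $(Q,\kappa^2)$. The same holds with $a'$ in place of $a$, and the inverses agree on the smaller space.

The scalar component of $\mathcal A_0^{-1}(0,1)$ has $z$-derivative $-\|g_0\|^2$ at $(Q,\kappa^2)$. By the implicit function theorem, each $u$ in a small ball $\|u-Q\|<\delta_0$ has a unique $0$-eigenvalue $\lambda(u)$ near $\kappa^2$. Its eigenspace is spanned by a function $\varphi(u)$ with $\ell(\varphi(u))=1$. Both $\lambda$ and $\varphi$ are analytic in $u$. Define
$$(\varphi^\sharp,\beta_0,\dots,\beta_N)=\mathcal A(u,\lambda(u))^{-1}(0,1),\qquad\beta(u)=(\beta_1,\dots,\beta_N).$$
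Applying $\mathcal A_0^{-1}$ to the equation for $\varphi^\sharp$ gives
$$\|\varphi(u)-\varphi^\sharp\|_{X_{a_0}}\le C|\beta(u)|.\tag{17}$$

Differentiating that equation at $Q$ and pairing with $g_n$ gives
$$d\beta_n(Q)v=\int vg_0\bar g_n=\kappa\int v\,\partial_x(e^{\kappa_nx}\operatorname{sech}\kappa x)\,e^{iny},\qquad 1\le n\le N.$$
This map from real $L^2$ to $\mathbb C^N$ is onto. Thus, for small $\delta_0$, the set $W^-=\beta^{-1}(0)$ is a real-analytic manifold of codimension $2N$. Near $Q$ we have $|\beta(u)|\asymp\operatorname{dist}(u,W^-)$. Let $W$ be the reflection of $W^-$ in $x$.

### A quantity that grows backward in time

Fix a smooth function $\vartheta\ge0$ supported in $[-1,2]$ and equal to $1$ on $[0,1]$. For integers $R\ge0$ and $\varphi=\varphi(u)$, put
$$M_R=\int\vartheta(x+R)|\varphi|^2,\qquad\rho_R=e^{-aR}(M_R/M_0)^{1/2}.$$
Note that $M_0\asymp1$.

Apply Lemma 6 with weights $a<a_0$ and $\omega=\omega_{-R}$ to
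$$(L_0-\kappa^2)\varphi=\big(\lambda(u)-\kappa^2-(u-Q)\big)\varphi-Q\varphi.$$
Since $\|Q\varphi\|_{Y_a}\le C$, we obtain $h\in\operatorname{span}\{e^{-\kappa_nx-iny}\}_{n=1}^N$ with
$$\|\varphi-h\|_{X_\omega}\le C\delta_0\|\varphi\|_{X_\omega}+Ce^{aR}.$$
On this finite-dimensional span, $\|h\|_{X_\omega}^2\asymp\int\vartheta(x+R)|h|^2$ uniformly in $R$. For small $\delta_0$ it follows that
$$\|\varphi\|_{X_\omega}\lesssim M_R^{1/2}+e^{aR},\qquad\|\varphi-h\|_{X_\omega}\lesssim\delta_0M_R^{1/2}+e^{aR}.\tag{18}$$

We claim that, for $R\ge2$,
$$C^{-1}|\beta|e^{(a'-a)R}-1\le\rho_R\le C\big(1+|\beta|e^{a_0R}\big).\tag{19}$$
The upper bound follows from (17) and $\|\varphi^\sharp\|_{X_a}\le C$.

For the lower bound, let $\tilde\varphi=(1-\theta(x+R))\varphi$, with $\theta$ as in Section 4. Then $\mathcal A(\tilde\varphi,0)=(f,1)$, where $f$ is a commutator supported in $I_{-R}$. The bound for $\mathcal A^{-1}$ with weight $a'$ gives
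$$|\beta|\lesssim e^{-a'R}\|\varphi\|_{X(I_{-R})}.$$
Now (18) proves (19).

Fix $\varepsilon_0\ll\delta_0<\eta$. Suppose that $\|u_0-Q\|\le\varepsilon_0$ and $d(u(t))\le\varepsilon_0$ on $[-T,0]$. There is a $C^1$ function $\gamma$ with $\gamma(0)=0$ such that $w(t)=u(t,\cdot+\gamma(t))$ satisfies
$$\|w(t)-Q\|+|\gamma'(t)-4\kappa^2|\le C\varepsilon_0\le\delta_0/2.$$
Indeed, first impose $\int wQ'=0$ by the implicit function theorem. Testing (1) against translates of $Q'$ gives $\gamma'\int wQ''=\int(wQ''''+3w^2Q'')$, which yields the bound on $\gamma'$. Then subtract $\gamma(0)=O(\varepsilon_0)$.

Write $\rho_R(t)$ and $\beta(t)$ for the quantities attached to $w(t)$. Lemma 5 gives
$$\frac d{dt}\frac{M_R}{M_0}=\frac{\mathcal J_R}{M_0}-\frac{M_R\mathcal J_0}{M_0^2},$$
where, with $\vartheta$ evaluated at $x+R$,
$$\mathcal J_R=\int(4\vartheta'''-\gamma'\vartheta'+6w\vartheta')|\varphi|^2-12\vartheta'|\varphi_x|^2.$$
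For solutions in $E^\infty$ this is (7), because the identity does not depend on the normalization of $\varphi$. Every term is continuous in $w\in L^2$. So the identity extends to $E$ by approximation, keeping the same path $\gamma$.

We have $\mathcal J_0=O(\delta_0)$, because $g_0(x-4\kappa^2t)$ solves $\varphi_t=P\varphi$ for the exact soliton.

To evaluate $\mathcal J_R$, replace $(\varphi,w,\gamma')$ by $(h,0,4\kappa^2)$. The Fourier modes of $h$ decouple. Mode $n$ contributes its weighted mass multiplied by
$$32\kappa_n^3-8\kappa^2\kappa_n-24\kappa_n^3=-8n\kappa_n<0.$$
By (18), when $\rho_R\ge1$ this replacement makes an error $O\big((\delta_0+\rho_R^{-1}+e^{-\kappa R})M_R\big)$. Hence, if $\delta_0$ was chosen small enough, there are $R_0,\Lambda,c,C_1>0$ such that
$$-C_1\le\frac d{dt}\log\rho_R\le-c\qquad\text{whenever }R\ge R_0\text{ and }\rho_R\ge\Lambda.\tag{20}$$

### Upper bound for the exit time

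Let $\beta(0)\ne0$ be small. By (19), there is $R$ with $R_0\le R\lesssim|\log|\beta(0)||$ and $\rho_R(0)>\Lambda$. Then (20) and (19) give
$$\Lambda e^{cT}\le\rho_R(-T)\lesssim e^{a_0R}.$$
Thus $T\lesssim|\log|\beta(0)||$.

### Lower bound, and trapping on $W^-$

Fix $\varepsilon\le\varepsilon_0$. Suppose that $d(u(t))$ first reaches $\varepsilon$, backward in time, at a finite time $-T$. We claim that
$$|\beta(-T)|\ge c_\varepsilon>0\tag{21}$$
when $u_0$ is sufficiently close to $Q$.

Otherwise take $u_\nu(0)\to Q$ with $\beta_\nu(-T_\nu)\to0$. By (5), $T_\nu\to\infty$. Apply Lemma 8 at the times $-T_\nu$. Every profile has norm at least $\eta$, whereas $\|w_\nu(-T_\nu)-Q\|\le\delta_0/2<\eta$. So no profile can separate from $\gamma_\nu(-T_\nu)$. Along a subsequence, $w_\nu(-T_\nu)\to U$ strongly, where
$$\|U\|=\|Q\|,\qquad d(U)=\varepsilon,\qquad\lambda(U)=\kappa^2,\qquad\beta(U)=0.$$

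By (17), $\varphi(U)\in E_0(U)\cap E_N(U)$, and it spans $E_N(U)$. The first stage in the proof of Proposition 7 therefore removes the whole block $[0,N+1)$. So $U=U_b(0)\in\mathcal M$.

Since $d(U)>0$, the support of $b$ has at least three points. By Lemma 2(b) and (e), $d(U_b(t_1))>\varepsilon_0$ for some $t_1>0$. By (5), $d(u_\nu(t_1-T_\nu))>\varepsilon_0$ for large $\nu$. This contradicts the definition of $T_\nu$ and proves (21).

Let $\Lambda'>\max(\Lambda,2C)$, with $C$ as in (19). By (21) and (19), there is $R$ with
$$R_0\le R\le C'T+C_\varepsilon,\qquad\rho_R(-T)\ge\Lambda'e^{C_1T}.$$
By (20), $\rho_R(0)\ge\Lambda'$. Then (19) gives $|\beta(0)|\ge e^{-a_0R}$.

In particular, data in $W^-$ never exit. For all other data,
$$T\ge c'|\log|\beta(0)||-C'_\varepsilon.$$
The last constant is absorbed by decreasing $\delta$. This proves Theorem B(1) and B(2). ∎

## 7. Fission: proof of Theorem B(3)

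Fix $\varepsilon$. Let $u_\nu(0)\to Q$ in $L^2$, with $u_\nu(0)\in E\setminus W$. It suffices to prove the conclusion along a subsequence.

For a partition $\mathcal P$, let $\Sigma_{\mathcal P}(R)$ be the set of sums $\sum_sZ_s(x-x_s,y-y_s)$ with $x_s-x_{s+1}\ge R$. Call $\mathcal P$ *attained* if, along a subsequence, there are $t_\nu\ge0$ and $R_\nu\to\infty$ such that
$$\operatorname{dist}(u_\nu(t_\nu),\Sigma_{\mathcal P}(R_\nu))\to0.$$

At any sequence of nonnegative times, Lemma 9 gives an ordered train along a subsequence. Evolve it for a slowly diverging time, using (5) and Lemma 2(b). This shows:

> $(*)$ The partition formed by the union of the supports of its rows is attained.

Apply $(*)$ at the exit times $T_{\varepsilon_0}$, which are finite by B(2). At these times the train is not a translate of $Q$. So some partition with at least two parts is attained. Choose an attained $\mathcal P$ with the largest number $r$ of parts, and pass to its subsequence, with times $t_\nu$ and separations $R_\nu$.

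Fix $0<\alpha<\min\big(\varepsilon,\frac14\min_s(c_s-c_{s+1})\big)$.

**Claim.** If $\varepsilon'>0$ is small enough, the following holds. Suppose that $t_\nu'\ge0$, $V_\nu\in\Sigma_{\mathcal P}(R_\nu)$ and $\|u_\nu(t_\nu')-V_\nu\|\le\varepsilon'$. Then, along a subsequence, $u_\nu(t'_\nu)=V_\nu'+o(1)$. Here $V_\nu'$ is a sum of translates of the same waves, whose $x$-centres are within $\alpha$ of those of $V_\nu$.

To prove this, decompose $u_\nu(t_\nu')$ as an ordered train. Every profile and every $Z_s$ has norm at least $\eta>\varepsilon'$. So the profiles correspond bijectively, and in order, to the waves of $V_\nu$, with centres at bounded distance. In particular there are $r$ profiles.

By $(*)$ and the maximality of $r$, each row has two-point support. Thus each profile is a translate of some $Z_{k,m}$. After a bounded translation, it lies within $\varepsilon'$ of the corresponding $Z_s$. There are only finitely many partitions, and their ordered lists of masses are distinct. So for small $\varepsilon'$ the partition is $\mathcal P$. Finally, for small $\varepsilon'$, the inequality $\|Z_s(\cdot-x',\cdot-y')-Z_s\|\le\varepsilon'$ forces $|x'|<\alpha/2$. This proves the claim.

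Take $\varepsilon'\le\varepsilon$ as in the claim. For $V\in\Sigma_{\mathcal P}(R_\nu)$, let $V(t)$ be obtained by moving each centre by $c_st$. By (5), there is $\varepsilon''>0$ such that, for all large $\nu$, all $t'\ge0$ and all such $V$,
$$\|u_\nu(t')-V\|\le\varepsilon''\quad\Longrightarrow\quad\sup_{0\le t\le1}\|u_\nu(t'+t)-V(t)\|\le\varepsilon'.$$
The claim applies to every subsequence. Hence, for large $\nu$ and uniformly in $t'$ and $V$, we then obtain a sum $V'$ with $\|u_\nu(t'+1)-V'\|\le\varepsilon''$, whose centres are within $\alpha$ of those of $V(1)$. Since $c_s-c_{s+1}>2\alpha$, we again have $V'\in\Sigma_{\mathcal P}(R_\nu)$.

Starting at $t_\nu$, we can iterate this step indefinitely. So $u_\nu(t)$ stays within $\varepsilon'$ of $\Sigma_{\mathcal P}(R_\nu)$ for all $t\ge t_\nu$. In each unit of time the $s$th centre advances by $c_s$, with an error at most $\alpha<\varepsilon$. This gives the bound on the speeds.

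Finally, Lemma 2(e) gives $d(u_\nu(t))\ge\eta$ for all $t\ge t_\nu$, provided $\varepsilon'$ is small and $\nu$ is large. ∎
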